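\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ini}{\mathrm{in}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Darcy's flow with arbitrary contact angle]
{Darcy's flow with arbitrary contact angle -- Well-posedness for Lipschitz
data and lubrication approximation}
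\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A two-dimensional liquid obeying Darcy's law is driven by surface tension and
meets a flat substrate at a moving contact point with prescribed angle
$\theta$. Kn\"upfer and Masmoudi proved global well-posedness near the wedge
for small $\theta$ and for regular data subject to compatibility conditions.
We prove it for every $\theta\in(0,\pi)$ and every Lipschitz interface whose
inclination differs from $\theta$ by at most $c\sin\theta$, where $c$ is a
universal constant. This class of data is scaling critical, and the initial
interface need not satisfy the contact angle condition. The solutions are
classical for positive times. As $\theta\to0$ they converge, globally in time,
to a solution of the thin-film equation at the rate $\theta^2$, and this rate
is exact. The main tool is a family of weighted energy estimates whose weights
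are powers of positive harmonic functions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and model}

The motion of an interface under Darcy's law and surface tension has been
studied extensively when the interface does not touch a wall. We refer to
\cite{CP,ES} for classical solutions, to \cite{Ng,CHN,La} for rough initial
data, and to \cite{AP} for self-similar solutions starting from a nearly flat
corner. Much less is known if the interface ends on a solid, so that the liquid
occupies a domain with a moving corner. This paper concerns the basic
configuration of this kind, a perturbed wedge.

Let the liquid fill a domain $\Omega\subset\{y>0\}$, bounded by a half-line of
the substrate $\{y=0\}$ and by a free interface $\Gamma$. With all material
constants equal to one, the pressure $\Pi$ and the normal velocity $V_n$ of
$\Gamma$ satisfy
\begin{equation}\label{darcy}
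\left\{\begin{aligned}
&\Delta\Pi=0 &&\text{in }\Omega,\\
&\Pi=\kappa,\quad V_n=-\partial_n\Pi &&\text{on }\Gamma,\\
&\Pi_y=0 &&\text{on }\partial\Omega\cap\{y=0\},\\
&\Omega\text{ has opening angle }\theta\quad &&\text{at the contact point.}
\end{aligned}\right.
\end{equation}
Here $n$ is the outer normal, $\kappa$ is the curvature, and
$\theta\in(0,\pi)$ is given by Young's law. The wedge of angle $\theta$ is a
stationary solution. For $\theta\to0$, the rescaled height $h$ of the liquid
formally solves the thin-film equation
\begin{equation}\label{tfe}
h_t+(hh_{xxx})_x=0\ \ \text{for }x>s(t),\qquad
h=0,\ \ h_x=1,\ \ h_{xxx}=\dot s\ \ \text{at }x=s(t).
\end{equation}

Bazaliy and Friedman \cite{BF} constructed solutions of \eqref{darcy} whose
contact points stay at rest. Moving contact points were first treated by
Kn\"upfer and Masmoudi \cite{KM1,KM}. Their main theorem
\cite[Theorem 3.1]{KM} gives global well-posedness near the wedge, with bounds
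that are uniform as the angle tends to zero. It requires the contact slope to
be less than $\pi/(3(2k+1))$, where $k\ge1$ is a regularity index. The data
have to be small in a weighted Sobolev space of high order and have to satisfy
compatibility conditions. Convergence to \eqref{tfe} is obtained along a
subsequence \cite[Theorem 3.2]{KM}. An earlier lubrication limit, for weak
solutions and zero contact angle, is due to Giacomelli and Otto \cite{GO}.

To our knowledge, the restriction to small angles has not been removed for
\eqref{darcy}, apart from $\theta=\pi/2$, where a reflection eliminates the
corner. Bocchi, Castro and Gancedo \cite{BCG} prove a priori estimates for
smooth solutions and all angles in a different model, in which the angle is
dynamic and the contact point dissipates energy. For Stokes flow with a fixed
angle, Gnann, Kn\"upfer, Lam, Masmoudi and Sauer \cite{GKLMS} have recently
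obtained local well-posedness, again for small angles and compatible data.

Our first result removes the restriction on the angle, the regularity
assumptions beyond Lipschitz continuity, and the compatibility conditions. We
show that \eqref{darcy} is globally well-posed for every $\theta\in(0,\pi)$,
provided that the inclination $\alpha_\ini$ of the initial interface satisfies
\begin{equation}\label{angle-cond}
\|\alpha_\ini-\theta\|_{L^\infty}\le c\sin\theta
\end{equation}
with a universal constant $c>0$. This condition is invariant under the scaling
of the problem. Its dependence on $\theta$ is optimal at both ends of the
range, since with $c=\pi/2$ it would allow the interface to lie on the
substrate. It includes interfaces that start with a wrong contact angle, or
with none at all. Our second result is the lubrication approximation for these
data, for the whole family $\theta\to0$, on all time scales, and with the exact
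rate $\theta^2$.

We outline the method. The dissipation $\int|\nabla\Pi|^2$ controls the slope
of the interface locally in $H^{3/2}$, and hence in $L^\infty$. In the weak
formulation, the nonlinearity consists only of products and compositions with
bounded functions. One can therefore work at the level of the energy, where no
expansion at the corner is needed. Since Lipschitz data have infinite energy,
the energy estimate must be localized. The problem is nonlocal, so the weights
can decay only algebraically, and yet they must be integrable along the
interface. We use weights $W^{3/4}$, where $W$ is a positive harmonic function
that decays like $r^{-3/2}$ along the interface. For these weights the
commutator in the bulk has a good sign, for every angle. The transition from a
third order to a fourth order equation is then carried by a single length
scale.

Several ingredients are borrowed. Scale invariant spaces for Lipschitz data
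follow Koch and Lamm \cite{KL}; see \cite{Jo,Se} for the thin-film equation
with zero contact angle. Hardy inequalities derived from positive solutions are
classical \cite{Ag}, and so are maximal regularity in weighted H\"older spaces
\cite{Lu} and the parameter trick for analyticity \cite{An}. The interface is
written as a graph over the vertical axis, as in \cite{GKLMS}, where time
weights are also suggested as a way to avoid compatibility conditions. To gain
regularity at an arbitrary angle, we view the kinematic condition as a Neumann
condition, as in \cite{BCG}. The lubrication estimate rests on the gradient
flow structure of \cite{Ot,GO} and on the convexity of the thin-film energy
near the wedge in mass coordinates, cf.\ \cite{Es}.

\emph{Structure of the paper.} Section \ref{sec-setting} contains the
formulation on a fixed domain and the norms. The results are stated in Section
\ref{sec-results}. They are proved in Section \ref{sec-proofs}, using the
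weighted inequalities of Section \ref{sec-weights}, the linear theory of
Section \ref{sec-linear}, and a corner estimate from Section \ref{sec-corner}.

Constants $c,C>0$ are universal unless stated otherwise. In particular, they do
not depend on $\theta$.

\section{Setting and norms}\label{sec-setting}

\subsection{Transformation onto a fixed domain}

We identify $\R^2$ with $\C$ and let $t$ be the physical time multiplied by
$\theta$. The interface is parametrized by
\[
z(t,r)=re^{i\theta}+\xi(t,r),\qquad r\ge0,
\]
with a real function $\xi$, and the liquid lies to its right. The contact point
is $s(t)=\xi(t,0)$. We put $f=\xi_r$. In terms of the inclination
$\alpha=\arg z_r$ we have $f=\sin(\theta-\alpha)/\sin\alpha$. Thus
\eqref{angle-cond} with $c\le\frac12$ implies $\|f_\ini\|_\infty\le2c$, and the
contact angle condition reads $f(t,0)=0$. The curvature is
\[
\kappa=\sin\theta\,\partial_r\Phi(f),\qquad
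\Phi(f)=\int_0^f(1+2u\cos\theta+u^2)^{-3/2}\,du .
\]
We write $g=\Phi(f)$ and $\Psi=\Phi^{-1}$. Both $\Phi$ and $\Psi$ are
holomorphic and bounded on a disc around $0$, uniformly in $\theta$, and
$\Psi(g)=g+O(g^2)$.

If $\|f\|_\infty<1$, then $Z(z)=z+\xi(t,|z|)$ is a bi-Lipschitz map of the plane
which preserves horizontal lines. It maps the wedge $\{0<\arg z<\theta\}$ onto
$\Omega(t)$. On the wedge we use the coordinates $re^{i\theta v}$ with
$(r,v)\in S=(0,\infty)\times(0,1)$, and we set
\[
d\mu=r\,dr\,dv,\qquad \nabla=\Big(\partial_r,\frac1{\theta r}\partial_v\Big),
\qquad P=\frac{\Pi}{\sin\theta},\qquad p=P\circ Z .
\]
We write $q\in H^1_\loc$ if $|q|^2+|\nabla q|^2$ is $\mu$-integrable on
$S\cap\{r<R\}$ for all $R$, and $q\in H^1_c$ if in addition $q$ vanishes for
large $r$. As a function of $re^{i\pi v}$, such a $q$ belongs to $H^1$ of every
half-disc. Hence it has a trace $q(\cdot,1)\in L^6_\loc([0,\infty))$.

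The first and third lines of \eqref{darcy} and the kinematic condition say that
\begin{equation}\label{neumann}
\int_{\Omega(t)}\nabla P\cdot\nabla Q\,dx\,dy
=\theta\int_0^\infty\xi_t\,Q(z(t,r))\,dr
\end{equation}
for all $Q\in H^1(\Omega(t))$ with bounded support. After the change of
variables, \eqref{darcy} becomes
\begin{equation}\label{weak}
\left\{\begin{aligned}
&\int_0^\infty\xi_t\,q(\cdot,1)\,dr=\int_Sa(f)\nabla p\cdot\nabla q\,d\mu
\qquad\text{for all }q\in H^1_c,\\
&p(\cdot,1)=\partial_r\Phi(f),\qquad f(t,0)=0,
\end{aligned}\right.
\end{equation}
where
\[
a(f)=\frac1{1+f\cos\theta v}
\begin{pmatrix}1&f\sin\theta v\\ f\sin\theta v&1+2f\cos\theta v+f^2\end{pmatrix}.
\]

We include the case $\theta=0$ by the convention that functions on $S$ are then
independent of $v$ and $\nabla=(\partial_r,0)$. In this case \eqref{weak} says
that $\int_0^r\xi_t=-rp_r/(1+f)$ and $p=f_r/(1+f)^3$. For the function $h$
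defined by $h(t,r+\xi(t,r))=r$ this means $p=-h_{xx}$ and
$hh_{xxx}=\int_0^r\xi_t$, which is \eqref{tfe}. For all $\theta\in[0,\pi)$,
problem \eqref{weak} is invariant under
\begin{equation}\label{scaling}
(\xi,p)\mapsto\big(k^{-1}\xi(k^3t,kr),\,kp(k^3t,kr,v)\big),\qquad k>0 .
\end{equation}

\subsection{Length scale and weights}

Within time $T$, the flow smooths the interface near $r$ on the scale
\[
\ell_T(r)=\min\big\{(T(r+T^{1/3}))^{1/4},\ (\pi T/\theta)^{1/3}\big\}.
\]
We have $\ell_T(0)=T^{1/3}$, $\ell_{k^3T}(kr)=k\ell_T(r)$ and
\begin{equation}\label{ell-mon}
(T/T')^{1/4}\ell_{T'}\le\ell_T\le(T/T')^{1/3}\ell_{T'}\qquad\text{for }T'\le T.
\end{equation}
The function $\ell=\ell_1$ satisfies
\begin{equation}\label{ell}
\ell\ge1,\qquad 0\le\ell'\le\tfrac14,\qquad\ell^4=\min\{1+r,\ \pi\ell/\theta\}.
\end{equation}
For $\rho\ge0$ and $L>0$ let $W_0(r)=(1+(r-\rho)^2/L^2)^{-3/4}$ and
\begin{equation}\label{poisson}
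W(r,v)=\int_\R\mathsf P_v(u)\,W_0(re^{\theta u})\,du,\qquad
\mathsf P_v(u)=\frac{\cos(\pi v/2)\cosh(\pi u/2)}{\cosh\pi u+\cos\pi v}.
\end{equation}
Here $\mathsf P_v$ is the Poisson kernel of the strip $|v|<1$ for even data.
Thus $0<W\le1$, and $W$ is harmonic in the wedge with $W(\cdot,1)=W_0$ and
$W_v(\cdot,0)=0$. For $\theta=0$ we have $W=W_0$. The weights are
\[
\om=\om_{\rho,L}=L^{-1}W^{3/4},\qquad
\om_0=\om(\cdot,1)=L^{-1}\big(1+(r-\rho)^2/L^2\big)^{-9/16}.
\]
Note that $\int\om_0\,dr\le C$. We let
\[
\WW_T=\{\om_{\rho,L}:\ \rho\ge0,\ L\ge M\ell_T(\rho)\},
\]
where $M\ge1$ is a universal constant, fixed in \eqref{fix-M}. These families
decrease as $T$ grows.

\subsection{Norms for the profile and the pressure}

For functions $g$ on $(0,\infty)$ and vector fields $F$ on $S$, possibly complex
valued, we set
\[
\|g\|_\om^2=\int_0^\infty\om_0|g|^2dr,\qquad
\|F\|_\om^2=\int_S\om|F|^2d\mu,\qquad
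|\cdot|_T=\sup_{\om\in\WW_T}\|\cdot\|_\om .
\]
The norms $\|\cdot\|_{1/\om}$ are formed with the reciprocal weights. From
\eqref{ell-mon} and from $\om_{\rho,L}\le k\,\om_{\rho,kL}$ for $k\ge1$ we get
\begin{equation}\label{norm-mon}
|g|_T\le C\|g\|_\infty,\qquad
|\cdot|_T\le|\cdot|_{T'}\le(T/T')^{1/6}|\cdot|_T\quad\text{for }T'\le T .
\end{equation}
Let $V$ be the space of pairs $(g,p)\in H^1_\loc([0,\infty))\times H^1_\loc$ with
\[
p(\cdot,1)=g_r,\qquad\|g\|_\om^2+\|\nabla p\|_\om^2<\infty .
\]
Any two weights are comparable, so $V$ does not depend on $\om$. It is a Hilbert
space by Lemma \ref{lem-trace}. Let $V_0$ be the subspace where $g(0)=0$, and
let $V_c$ consist of the pairs in $V$ that vanish for large $r$. For
$(\varphi,q)\in V_c$, equation \eqref{weak} gives
\begin{equation}\label{weak-f}
\int_0^\infty f_t\,\varphi\,dr+\dot s\,\varphi(0)
+\int_Sa(f)\nabla p\cdot\nabla q\,d\mu=0 .
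\end{equation}

For functions of $t\in(0,T)$, where $T\le\infty$, we define
\begin{align*}
[u]_{\beta,\sigma}&=\sup\ t^\sigma\Big(|u(t)|_t
+\Big(\frac t{t-t'}\Big)^{\beta}|u(t)-u(t')|_t\Big),\\
\|g\|_{\mathcal A}&=[g]_{3/4,0}+\sup\Big(\|g(t)\|_\infty
+\Big(\frac t{t-t'}\Big)^{1/4}\|g(t)-g(t')\|_\infty\Big).
\end{align*}
Both suprema are taken over $0<t/2\le t'<t<T$. The solution space $\XX_T$ is the
Banach space of maps $(g,p):(0,T)\to V_0$ with finite norm
\[
\|(g,p)\|_{\XX_T}=\|g\|_{\mathcal A}+[\nabla p]_{1/4,1/2}.
\]
The norm of $\XX_\infty$ is invariant under \eqref{scaling}.

\subsection{Notion of solution}

The following definition imposes no bounds as $t\to0$.

\begin{definition}\label{def-sol}
A \emph{solution} on $(0,T)$ is a real pair $(\xi,p)$ such that
\begin{enumerate}
\item $s\in C^1((0,T))$, $f\in C^1((0,T);L^\infty)$ and $\|f(t)\|_\infty<1$;
\item $(\Phi(f(t)),p(t))\in V_0$ and $|\nabla p(t)|_1<\infty$, and
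$t\mapsto\nabla p(t)$ is locally $\frac14$-H\"older continuous for the norm
$|\cdot|_1$;
\item \eqref{weak} holds for every $t\in(0,T)$.
\end{enumerate}
It has initial datum $\xi_\ini$ if $\xi(t)\to\xi_\ini$ locally uniformly on
$[0,\infty)$ as $t\to0$.
\end{definition}

The condition $|\nabla p|_1<\infty$ excludes a flow imposed at infinity. It is
weaker than finiteness of the dissipation, since all weights in $\WW_1$ are
bounded by $1$.

\section{Statement and discussion of the results}\label{sec-results}

\subsection{Statement of results}

\begin{theorem}[Darcy flow]\label{thm-main}
There are universal constants $0<\eps_0<\eps_1<1$ and $C$, with
$C\eps_0<\eps_1$, such that the following holds for every $\theta\in[0,\pi)$.
Let $\xi_\ini:[0,\infty)\to\R$ be Lipschitz, let $f_\ini=\xi_\ini'$, and assume
that $\eps:=\|f_\ini\|_\infty\le\eps_0$. Then there is a solution on $(0,\infty)$
with initial datum $\xi_\ini$. It satisfies $\|(g,p)\|_{\XX_\infty}\le C\eps$
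and, for all $t>0$, $r\ge0$ and integers $k\ge0$,
\begin{gather}
\|\partial_t^kf(t)\|_\infty+t^{1/2}|\partial_t^k\nabla p(t)|_t
\le C^{k+1}k!\,\eps\,t^{-k},\label{est-main}\\
|\xi(t,r)-\xi_\ini(r)|+t|\xi_t(t,r)|\le C\eps\,\ell_t(r).\label{est-xi}
\end{gather}
The map $f_\ini\mapsto(g,p)$ is analytic and $C$-Lipschitz from $L^\infty$ to
$\XX_\infty$. Every solution on an interval $(0,T)$ with the same initial datum
and with $\liminf_{t\to0}\|f(t)\|_\infty<\eps_1$ coincides with this one.
\end{theorem}

In the next statement, $C^\gamma$ is the H\"older space of non-integer order
$\gamma$.

\begin{theorem}[Regularity]\label{thm-reg}
Let $\theta\in(0,\pi)$. The solution of Theorem \ref{thm-main} is a classical
solution of \eqref{darcy} for $t>0$. More precisely,
$\xi\in C^\infty((0,\infty)^2)$, and
\[
\xi\in C^\infty\big((0,\infty);C^{2+\gamma}([0,R])\big),\qquad
\Pi(t)\in C^\gamma_\loc\big(\overline{\Omega(t)}\big)
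\]
for all $R>0$ and all non-integer $\gamma\in(1,\pi/\theta)$. In particular, the
velocity is continuous up to the contact point, and the contact point moves
with the liquid.
\end{theorem}

To state the lubrication limit, we fix $\xi_\ini$ as in Theorem \ref{thm-main}.
For $\theta\in[0,1]$ let $\xi^\theta$ be the solution with datum
$\xi_\ini(r\cos\theta)$, and let $s^\theta$ be its contact point. Define the
height $h^\theta$ by
\[
h^\theta\big(t,r\cos\theta+\xi^\theta(t,r)\big)=r\cos\theta,\qquad
h^\theta(t,x)=0\ \text{ for }x\le s^\theta(t).
\]
For $\theta>0$ the interface is $y=\tan\theta\,h^\theta$, while $h^0$ solves
\eqref{tfe}. All $h^\theta$ have the same initial value. We compare them in the
mass coordinate $m\ge0$, defined by
\begin{equation}\label{mass}
\int_{s^\theta(t)}^{X^\theta(t,m)}h^\theta\,dx=\frac{m^2}2 .
\end{equation}
With $Y=X^\theta-X^0$ and $w_T=(1+m/T^{1/3})^{-5}$, the scale invariant error is
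\[
\EE_T(\theta)=T^{-4/3}\Big(\sup_{t\le T}\int_0^\infty w_T\,mY^2\,dm
+\int_0^T\!\!\int_0^\infty w_T\,(Y_m^2+m^2Y_{mm}^2)\,dm\,dt\Big).
\]
The first term is a localized squared Wasserstein distance. The second controls
the difference of the slopes at points of equal mass, see \eqref{h-lagr}.

\begin{theorem}[Convergence]\label{thm-conv}
For all $\theta\in(0,1]$ and all $T>0$ we have
$\EE_T(\theta)\le C\eps^2\theta^4$. Moreover,
\begin{gather}
\frac1T\int_0^T\Big(|s^\theta-s^0|^2
+\sup_{x\le\xi_\ini(0)+T^{1/3}}|h^\theta-h^0|^2\Big)dt
\le C\eps^2\theta^4\,T^{2/3},\label{conv-h}\\
|s^\theta(T)-s^0(T)|\le C\eps\,\theta^2\log(2/\theta)\,T^{1/3}.\label{conv-s}
\end{gather}
If $\xi_\ini\notin H^2_\loc((0,\infty))$, then
$\liminf_{\theta\to0}\theta^{-4}\EE_T(\theta)>0$ for every $T>0$.
\end{theorem}

Since the data may be homogeneous, we can also describe how the liquid responds
to a mismatch between its apparent angle and Young's angle.

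\begin{corollary}[Motion of the contact point]\label{cor-ss}
Let $\theta\in[0,\pi)$ and $0<|f_*|\le\eps_0$. The solution with datum $f_*r$ is
self-similar, and $s(t)=s_*t^{1/3}$ with $s_*f_*>0$. If $\xi_\ini$ is as in
Theorem \ref{thm-main} and $(\xi_\ini(r)-\xi_\ini(0))/r\to f_*$ as $r\to0$,
respectively $r\to\infty$, then $t^{-1/3}(s(t)-\xi_\ini(0))\to s_*$ as $t\to0$,
respectively $t\to\infty$.
\end{corollary}

Thus the contact point advances without waiting time if the initial angle
exceeds $\theta$, which is the case $f_*<0$. It recedes if the initial angle is
less than $\theta$.

\subsection{Discussion}

The norm of the data in \cite{KM} controls the supremum of the relative
perturbation of the slope, so those data are covered by Theorem
\ref{thm-main} when they are small. The regularity obtained in
\cite[Corollary 3.4]{KM} amounts to about $\pi/(2\theta)$ derivatives at the
contact point. This is the first corner exponent of the mixed boundary value
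problem for the pressure, and for obtuse angles it would allow an unbounded
velocity. Theorem \ref{thm-reg} shows that this singularity is absent for
$t>0$.

We do not treat large data or the compact droplets of
\cite[Theorem 3.3]{KM}. We also do not claim that the exponent $\pi/\theta$ in
Theorem \ref{thm-reg} is sharp, or that the logarithm in \eqref{conv-s} is
necessary.

\section{Proof of Theorems \ref{thm-main}--\ref{thm-conv}}\label{sec-proofs}

The proofs in this section use Sections \ref{sec-weights}--\ref{sec-corner},
which are independent of them. The constant $\eps_0$ is decreased finitely many
times.

\subsection{Proof of Theorem \ref{thm-main}}

The linear estimate is the following. It is proved in Section \ref{sec-linear}.

\begin{proposition}\label{prp-linear}
Let $\theta\in[0,\pi)$, $0<T\le\infty$ and
$\|(G,F)\|:=[G]_{3/4,0}+[F]_{1/4,1/2}<\infty$. There is exactly one
$(g,p)=\mathcal L(G,F)\in\XX_T$ such that
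\begin{equation}\label{linear}
\int_0^\infty(g(t)-G(t))\,\varphi\,dr
+\int_0^t\!\!\int_S(\nabla p+F)\cdot\nabla q\,d\mu\,dt'=0
\end{equation}
for all $t\in(0,T)$ and all $(\varphi,q)\in V_c\cap V_0$. It satisfies
$\|(g,p)\|_{\XX_T}\le C\|(G,F)\|$.
\end{proposition}

We insert a complex parameter $\tau$ into the nonlinearity and set
\[
\mathcal N_\tau(g,p)=\big(g-\Psi(g),\ (\tau a(\Psi(g))-I)\nabla p\big).
\]

\begin{proposition}\label{prp-nonlinear}
Let $0<\varrho\le c$. The map $(\tau,g,p)\mapsto\mathcal N_\tau(g,p)$ is
holomorphic for $|\tau-1|<2\varrho$ and $\|(g,p)\|_{\XX_T}<2\varrho$, with values
in the space of data of Proposition \ref{prp-linear}. It is
$C\varrho$-Lipschitz in $(g,p)$, and $\mathcal N_\tau(0)=0$.
\end{proposition}

\begin{proof}
We have $|g\,u|_t\le\|g\|_\infty|u|_t$. The product rule for differences in time
therefore gives
\[
\|g_1g_2\|_{\mathcal A}\le C\|g_1\|_{\mathcal A}\|g_2\|_{\mathcal A},\qquad
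[gF]_{1/4,1/2}\le C\|g\|_{\mathcal A}[F]_{1/4,1/2}.
\]
Furthermore $g-\Psi(g)=\sum_{n\ge2}b_ng^n$ and
$a(\Psi(g))=I+\sum_{n\ge1}a_n(v)g^n$ with $|b_n|+|a_n|\le C^n$. The claim follows
by summing these series.
\end{proof}

\emph{Existence.} We fix a small universal $\varrho$ and then a small universal
$\eps_2$. For $\eps=\|f_\ini\|_\infty\le\eps_2$, $|\tau-1|\le\varrho$ and any
$T\le\infty$, the map
\[
(g,p)\mapsto\mathcal L\big((f_\ini,0)+\mathcal N_\tau(g,p)\big)
\]
is a $\frac12$-contraction of the closed ball of radius $\varrho$ in $\XX_T$.
Here we use that $[f_\ini]_{3/4,0}\le C\eps$ by \eqref{norm-mon}. The fixed point
$(g^\tau,p^\tau)$ has norm at most $C\eps$. It is holomorphic in $(\tau,f_\ini)$,
Lipschitz in $f_\ini$, and real if $\tau$ and $f_\ini$ are real. With
$f=\Psi(g)$, the fixed point equation is equivalent to
\begin{equation}\label{integrated}
\int_0^\infty(f(t)-f_\ini)\,\varphi\,dr
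+\tau\int_0^t\!\!\int_Sa(f)\nabla p\cdot\nabla q\,d\mu\,dt'=0
\end{equation}
for all $(\varphi,q)\in V_c\cap V_0$. Let $T=\infty$ and $(g,p)=(g^1,p^1)$. Then
\eqref{integrated} shows that $f(t)\to f_\ini$ weakly-$*$ in $L^\infty$ as
$t\to0$.

For real $\tau$ close to $1$, the pair $(g,p)(\tau\,\cdot)$ solves
\eqref{integrated}. By \eqref{norm-mon} its norm is at most $C\eps\le\varrho$, so
it equals $(g^\tau,p^\tau)$. Cauchy's estimates in $\tau$ now give
\eqref{est-main}.

\emph{The contact point.} For $t>0$ consider the linear functional
\[
q\mapsto\int_Sa(f)\nabla p\cdot\nabla q\,d\mu
-\int_0^\infty\Big(\int_0^rf_t\Big)q(r,1)\,dr
\]
on $H^1_c$. If $\int q(\cdot,1)\,dr=0$, then $q$ and
$\varphi=\int_0^rq(\cdot,1)$ form a pair in $V_c\cap V_0$, and the functional
vanishes by the time derivative of \eqref{integrated}. It is therefore a
multiple of $\int q(\cdot,1)\,dr$. We call the factor $\dot s(t)$. It is analytic
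in $t$, and \eqref{weak} holds with $\xi_t:=\dot s+\int_0^rf_t$.

To bound $\xi_t(t,\rho)$ we may take $t=1$, by scaling. Let
$\om=\om_{\rho,M\ell(\rho)}$, and let $e\ge0$ be a standard bump function on
$(\rho,\rho+\ell(\rho))$ with integral $1$. By Lemma \ref{lem-ext}, $e$ is the
trace of some $q\in H^1_c$ with $\|\nabla q\|_{1/\om}\le C\ell(\rho)$. Hence
$|\int\xi_te\,dr|\le C\eps\ell(\rho)$. Since $|f_t|\le C\eps$, we get
$|\xi_t(1,\rho)|\le C\eps\ell(\rho)$. Thus $|\xi_t|\le C\eps\ell_t/t$ for all
$t$, and by \eqref{ell-mon} this is integrable at $t=0$. We set
$\xi=\xi_\ini+\int_0^t\xi_t$. Then $\xi_r=f$, so $(\xi,p)$ is a solution with
datum $\xi_\ini$, and \eqref{est-xi} holds.

\emph{Uniqueness.} Let $(\tilde\xi,\tilde p)$ be any solution on $(0,T)$, and
suppose that $\|\tilde f(t_0)\|_\infty\le\eps_2$ for some $t_0\in(0,T)$. By
\eqref{norm-mon} we have $t^{1/2}|\cdot|_t\le t^{1/3}|\cdot|_1$ for $t\le1$.
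Together with Definition \ref{def-sol} this gives
\[
\limsup_{T'\to0}\|(\tilde g,\tilde p)(t_0+\cdot)\|_{\XX_{T'}}
\le C\eps_2<\varrho,
\]
if $\eps_2$ was chosen small enough. The shifted pair satisfies
\eqref{integrated} with $\tau=1$ and datum $\tilde f(t_0)$. It is therefore the
fixed point on a short interval. Consequently, if two solutions have the same
$f(t_0)$, of norm at most $\eps_2$, then their pairs $(g,p)$ agree for a short
time after $t_0$.

Choose $\eps_1\le\eps_2$ so small that data of norm at most $\eps_1$ lead to
$\|f(t)\|_\infty\le\eps_2$ for all $t$. Suppose that $\tilde\xi$ has datum
$\xi_\ini$ and that $\|\tilde f(t_n)\|_\infty\le\eps_1$ for a sequence $t_n\to0$.
By the previous paragraph and by continuity in $L^\infty$, the pair
$(\tilde g,\tilde p)(t_n+\cdot)$ is the fixed point with datum $\tilde f(t_n)$ on
all of $(0,T-t_n)$. So its norm in $\XX_{T-t_n}$ is at most $\varrho$. Letting
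$n\to\infty$, we find $\|(\tilde g,\tilde p)\|_{\XX_T}\le\varrho$. Since
$\tilde f(t_n)\to f_\ini$ weakly-$*$, the pair satisfies \eqref{integrated} with
datum $f_\ini$. Hence $(\tilde g,\tilde p)=(g,p)$, and \eqref{weak} gives
$\tilde\xi=\xi$. Finally we choose $\eps_0$ with $C\eps_0<\eps_1$. \qed

\subsection{Proof of Theorem \ref{thm-reg}}

By \eqref{neumann}, $P$ is harmonic. Let $\psi$ be its stream function, that is
$(\psi_y,-\psi_x)=-\nabla P$. The left-hand side of \eqref{neumann} equals
$\int_{\partial\Omega}\psi\,dQ$ for smooth $Q$. Hence, after adding a constant,
\begin{equation}\label{stream}
\psi=0\ \text{ on the substrate},\qquad\psi(z(t,r))=\theta\int_0^r\xi_t .
\end{equation}
This is a pure Dirichlet problem. We use the following lemma, proved in Section
\ref{sec-corner}.

\begin{lemma}\label{lem-corner}
Let $\gamma\in(1,\pi/\theta)$ be a non-integer. Let
$\xi,b\in C^\gamma_\loc([0,\infty))$ with $\|\xi'\|_\infty\le\frac12$ and
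$\xi'(0)=b(0)=0$. Let $\psi\in H^1_\loc(\overline\Omega)$ be harmonic, with
$\psi=0$ on the substrate and $\psi(z(r))=b(r)$. Then
$\psi\in C^\gamma_\loc(\overline\Omega)$, with local bounds in terms of $\theta$,
$\gamma$ and the local norms of $\xi$, $b$ and $\psi$ in these spaces.
\end{lemma}

All bounds below are locally uniform in $t>0$. By Lemma \ref{lem-trace}, $g_r$ is
bounded in $L^2_\loc$, so $\xi$ is bounded in $C^{3/2}_\loc([0,\infty))$.

Suppose that $\xi$ is bounded in $C^\gamma_\loc([0,\infty))$ for a non-integer
$\gamma>1$. Since $\xi$ is smooth in $t$ with values in $C^0_\loc$, its $n$-th
difference in time with step $d$ is $O(d^n)$ in $C^0_\loc$. By interpolation it
is $O(d^{\,n(1-\gamma'/\gamma)})$ in $C^{\gamma'}_\loc$ for $\gamma'<\gamma$. As
$n$ is arbitrary, $\xi$ is smooth in $t$ with values in $C^{\gamma'}_\loc$. In
particular, the boundary value in \eqref{stream} is bounded in $C^\gamma_\loc$.
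If $\gamma<\pi/\theta$, Lemma \ref{lem-corner} shows that $\psi$, and hence $P$,
is bounded in $C^\gamma_\loc(\overline\Omega)$. Since
$\partial_r\Phi(\xi_r)=P\circ z$, it follows that $\xi$ is bounded in
$C^{2+\gamma}_\loc([0,\infty))$.

Iteration gives the stated regularity up to the contact point. Away from it,
the same iteration works for every $\gamma$, with the usual Schauder estimates
in place of Lemma \ref{lem-corner}. At the contact point, the velocity of the
liquid and that of the contact point are both horizontal. They have the same
component along $n=(-\sin\theta,\cos\theta)$, so they are equal. \qed

\subsection{An energy inequality and the proof of Corollary \ref{cor-ss}}

Let $(\xi,p)$ be the solution of Theorem \ref{thm-main}, and let
$\om=\om_{0,M}\in\WW_1$. For a constant $|f_*|\le\eps_0$ put $g_*=\Phi(f_*)$ and
$B_*(f)=\int_{f_*}^f(\Phi-g_*)$, which is comparable to $(f-f_*)^2$. We apply
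Lemma \ref{lem-mult} with $T=1$ to $(g-g_*,p)\in V$ and insert the resulting pair
into \eqref{weak-f}. Since $|a(f)-I|\le C\eps$ and $C_0M^{-1/2}\le\frac14$, we
obtain
\begin{equation}\label{energy}
\frac d{dt}\int_0^\infty\om_0B_*(f)\,dr+\frac12\|\nabla p\|_\om^2
\le C\|f-f_*\|_\om^2+\om_0(0)\,g_*\dot s .
\end{equation}
The choice $f_*=0$ gives
\begin{equation}\label{carleson}
\int_0^1\|\nabla p\|_\om^2\,dt\le C\eps^2 .
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor-ss}]
The datum $f_*r$ is invariant under \eqref{scaling}. By uniqueness so is the
solution, and $s=s_*t^{1/3}$. By \eqref{carleson} there are $t_n\to0$ with
$t_n\|\nabla p(t_n)\|_\om^2\to0$. We apply Lemma \ref{lem-mult} to $(g,p)(t_n)$
and test \eqref{integrated} at time $t_n$ with the resulting pair. This gives
\[
\Big|\int\om_0\,(f(t_n)-f_*)\,g(t_n)\,dr\Big|
\le Ct_n^{1/2}\big(1+\|\nabla p(t_n)\|_\om\big)\to0 .
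\]
Also $\int\om_0(f(t_n)-f_*)g_*\,dr\to0$ by weak convergence. Subtracting, we get
$\|f(t_n)-f_*\|_\om\to0$. If $s_*f_*\le0$, then \eqref{energy} and Gronwall's
inequality imply $f\equiv f_*$. This contradicts $f(t,0)=0$.

For the second statement assume $\xi_\ini(0)=0$, and rescale the solution by
\eqref{scaling} with $k\to0$, respectively $k\to\infty$. The rescaled data
converge locally uniformly to $f_*r$. By \eqref{est-main} and Lemma
\ref{lem-trace}, along a subsequence $f$ converges locally uniformly in
$(0,\infty)\times[0,\infty)$, and $(g,p)(t)$ converges weakly in $V_0$ for every
$t>0$. The limit lies in the ball of radius $\varrho$ in $\XX_\infty$. By
dominated convergence in time, it satisfies \eqref{integrated} with datum $f_*$.
So it is the self-similar solution. The same limit in the time integral of
\eqref{weak} shows that the rescaled contact points converge. At $t=1$ this is
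the assertion.
\end{proof}

\subsection{Proof of Theorem \ref{thm-conv}}

By scaling we take $T=1$. We omit the superscript $\theta$ where possible and put
$\delta=\tan\theta$. Note that $|h_x-1|\le C\eps$ for $x>s$.

\emph{A weak form of the equation.} Define the mean velocity $U$ by
$hU=\cos\theta\int_0^r\xi_t$ at $x=r\cos\theta+\xi$. Then
$\partial_t\int_s^xh=-hU$. Let $e_\theta$ be given by
\[
e_\theta(1)=e_\theta'(1)=0,\qquad
e_\theta''(u)=\frac\delta\theta\,(1+\delta^2u^2)^{-3/2},\qquad
e_0(u)=\tfrac12(u-1)^2 .
\]
Let $\eta(x)$ vanish for large $x$, with $\eta'$ and $h\eta''$ bounded. We claim
that
\begin{equation}\label{euler}
\begin{split}
\int_s^\infty hU\eta\,dx={}&\int_s^\infty
\big[e_\theta'(h_x)(h\eta''+2h_x\eta')-e_\theta(h_x)\eta'\big]dx\\
&+\delta^2\int_s^\infty(R_1\eta'+R_2\,h\eta'')\,dx .
\end{split}
\end{equation}
The last term is absent for $\theta=0$. For $\theta>0$,
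\[
R_1=h^2h_xU,\qquad R_2=\frac1h\int_0^hy\,\hat\psi\,dy,\qquad
\hat\psi(x,y)=\frac{\cos\theta}\theta\,\psi(x,\delta y),
\]
and $\hat\psi(x,h)=hU$ by \eqref{stream}.

To prove the claim for $\theta>0$, we use the field $(\eta,-y\eta')$, which is
divergence free and tangent to the substrate. Its product with
$-\nabla P=(\psi_y,-\psi_x)$ gives
\[
\int_\Omega(\psi_y\eta+y\psi_x\eta')\,dx\,dy
=\frac\delta{\sin\theta}\int_s^\infty\kappa\,(h\eta)_x\,dx .
\]
We multiply by $\cos\theta/\theta$ and integrate the term $y\psi_x\eta'$ by parts
in $x$. The left-hand side becomes
$\int hU\eta-\delta^2\int(R_1\eta'+R_2h\eta'')$. Since
$\kappa=-\theta\,\partial_x(e_\theta'(h_x))$ and $h_x(s)=1$, the right-hand side
becomes $\int e_\theta'(h_x)(h\eta)_{xx}$. One more integration by parts, in the
term $e_\theta'(h_x)h_{xx}\eta$, gives \eqref{euler}. For $\theta=0$ we start from
$U=h_{xxx}$ and integrate by parts in the same way.

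We have $|\hat\psi_y(x,y)|\le|\nabla P(x,\delta y)|$ and $\hat\psi(x,0)=0$. Hence
\[
R_1^2+R_2^2\le Ch^3\int_0^h|\nabla P(x,\delta y)|^2dy .
\]
At a point $x+iy=Z(re^{i\theta v})$, the quantities $h(x)$, $x-s$ and $r$ are
comparable. Moreover $\om_{0,M}\ge c(1+r)^{-9/8}$ on $S$, by Lemma
\ref{lem-weight}(1). Therefore \eqref{carleson} gives
\begin{equation}\label{R-bound}
\int_0^1\!\!\int_s^\infty\frac{R_1^2+R_2^2}{(1+h)^5}\,dx\,dt
\le C\int_0^1\!\!\int_S\frac{|\nabla p|^2}{(1+r)^2}\,d\mu\,dt\le C\eps^2 .
\end{equation}

\emph{Mass coordinates.} By \eqref{mass}, at $x=X(t,m)$ we have
\begin{equation}\label{h-lagr}
X_t=U,\qquad h=\frac m{X_m},\qquad h_x=\frac1{X_m^2}-\frac{mX_{mm}}{X_m^3}.
\end{equation}
From $|h_x-1|\le C\eps$ and \eqref{mass} we get $|m/h-1|\le C\eps$. Thus
$A=(X_m-1,mX_{mm})$ satisfies $|A|\le C\eps$. Let $\zeta=\eta\circ X$ and
$\DD\zeta=(\zeta_m,m\zeta_{mm})$. Then
\[
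\eta'=\frac{\zeta_m}{X_m},\qquad
h\eta''=\frac{m\zeta_{mm}}{X_m^3}-\frac{mX_{mm}}{X_m^4}\,\zeta_m .
\]
The first integral on the right of \eqref{euler} therefore has the form
$-\int\mathcal S_\theta(A)\cdot\DD\zeta\,dm$, where $\mathcal S_\theta$ is a smooth
function near $0\in\R^2$. With $\mathbf e=(2,1)$ we have
$h_x-1=-\mathbf e\cdot A+O(|A|^2)$, so that
\[
\mathcal S_0(A)=(\mathbf e\cdot A)\,\mathbf e+O(|A|^2),\qquad
|\mathcal S_\theta(A)-\mathcal S_0(A)|\le C\theta^2|A| .
\]
We subtract the equations for $\theta$ and for $0$, with the same $\zeta$. This
gives
\begin{equation}\label{diff}
\int mY_t\,\zeta\,dm
+\int\big(\mathcal S_0(A^\theta)-\mathcal S_0(A^0)\big)\cdot\DD\zeta\,dm
=\theta^2\int(\mathcal R'+\mathcal R'')\cdot\DD\zeta\,dm .
\end{equation}
Here $\mathcal R'=\theta^{-2}(\mathcal S_0-\mathcal S_\theta)(A^\theta)$ is
bounded by $C\eps$. The term $\mathcal R''$ comes from the last integral in
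\eqref{euler}, and $|\mathcal R''|\le C(|R_1|+|R_2|)$. Since $A^\theta-A^0=\DD Y$,
\[
\mathcal S_0(A^\theta)-\mathcal S_0(A^0)
=(\mathbf e\cdot\DD Y)\,\mathbf e+O(\eps|\DD Y|).
\]

\emph{The upper bounds.} Let $w$ be smooth and nonincreasing, with $w=1$ on
$[0,1]$ and $w=m^{-5}$ for $m\ge2$. We take $\zeta=wY$ in \eqref{diff}. This is
justified by a cut-off at infinity, because $|Y|\le C(1+m)$, $|\DD Y|\le C$, and
$|Y_t|\le C(1+m)^{1/4}/t$ by \eqref{est-xi}. Integration by parts shows that
\[
\int w\,(\mathbf e\cdot\DD Y)^2dm
=\int\big(2(w-mw')Y_m^2+wm^2Y_{mm}^2\big)dm\ge\int w|\DD Y|^2dm .
\]
The difference $\DD(wY)-w\,\DD Y$ vanishes for $m\le1$ and is bounded by
$Cw(|Y|+|Y_m|)$. Interpolation on unit intervals gives, for every $d>0$,
\[
\int_1^\infty w\,(Y^2+Y_m^2)\,dm\le d\int w\,m^2Y_{mm}^2\,dm+C_d\int w\,mY^2dm .
\]
For small $\eps_0$, Young's inequality now yields
\[
\frac d{dt}\int w\,mY^2dm+\int w|\DD Y|^2dm
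\le C\int w\,mY^2dm+C\theta^4\int w\,|\mathcal R'+\mathcal R''|^2dm .
\]
By \eqref{est-xi} and dominated convergence, $\int wmY^2dm\to0$ as $t\to0$.
Gronwall's inequality and \eqref{R-bound} give $\EE_1(\theta)\le C\eps^2\theta^4$.

By the one-dimensional Sobolev inequality,
\[
\sup_{m\le2}\big(|Y|+m|Y_m|\big)^2\le C\int w\,(mY^2+|\DD Y|^2)\,dm .
\]
We have $Y(t,0)=s^\theta-s^0$. At $x=X^\theta(t,m)$, \eqref{h-lagr} gives
$|h^\theta-h^0|\le C(|Y|+m|Y_m|)$, and for $x\le s^\theta$ we have
$|h^\theta-h^0|\le C|Y(t,0)|$. Since $X^\theta(t,2)\ge\xi_\ini(0)+1$, this proves
\eqref{conv-h}.

By \eqref{est-main} and the definition of $\dot s$, the function $s^\theta-s^0$
extends holomorphically to a fixed neighbourhood of $J=[\frac12,1]$, with bound
$C\eps$. By Bernstein's theorem, it is approximated on $J$ up to $C\eps e^{-cn}$
by a polynomial $Q_n$ of degree $n$. The Legendre expansion gives
$\|Q_n\|_{L^\infty(J)}\le C(n+1)\|Q_n\|_{L^2(J)}$. We take $n$ of order
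$\log(2/\theta)$ and use \eqref{conv-h} to obtain \eqref{conv-s}.

\emph{The lower bound.} Suppose that $\EE_1(\theta)=o(\theta^4)$ along a sequence
$\theta\to0$. Let $\eta$ be smooth, nonincreasing and zero for large $x$, with
$\eta'$ compactly supported in $(\xi_\ini(0),\infty)$. Choose $t_1\le1$ such that
all contact points stay away from the support of $\eta'$ for $t\le t_1$. Let
$\phi\in C_c^\infty((0,t_1))$. We use $\zeta=\phi(t)\eta(X^0(t,m))$ in
\eqref{diff}, integrate in time, and move the time derivative onto $\zeta$. The
left-hand side is $o(\theta^2)$. Hence
\begin{equation}\label{lower}
\limsup_{\theta\to0}\Big|\iint\mathcal R''\cdot\DD\zeta\,dm\,dt\Big|
\le C_\eta\int|\phi|\,dt .
\end{equation}

We identify the limit. By \eqref{est-main} and Lemma \ref{lem-trace}, the
functions $h_x^\theta$ are locally equicontinuous in $\{t>0,\ x>s^0(t)\}$. So
$h^\theta$ and $h_x^\theta$ converge locally uniformly there, and so does
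$A^\theta$. The functions $U^\theta$ are locally bounded and converge weakly to
$U^0=h^0_{xxx}$, because $hU=-\partial_t\int_s^xh$. Next,
\[
R_2-\frac{h^2U}3=\frac1h\int_0^h\Big(\frac{h^2}6-\frac{y^2}2\Big)\hat\psi_y\,dy .
\]
The functions $\hat\psi$ and $\hat\psi_y$ are bounded in $L^2_\loc$, and
$\hat\psi_{yy}=-\delta^2\hat\psi_{xx}$. Thus every weak limit of $\hat\psi_y$ is
independent of $y$. As the bracket has mean zero on $(0,h)$, the right-hand side
tends to zero weakly. Since $\phi$ is arbitrary, \eqref{lower} shows that
$h=h^0$ satisfies
\[
\Big|\int h_{xxx}\big(h^2h_x\eta'+\tfrac13h^3\eta''\big)dx\Big|\le C_\eta
\qquad\text{for a.e. }t<t_1 .
\]
Now we use the identities
\begin{align*}
h^2h_xh_{xx}&=\tfrac12(h^2h_x^2)_x-hh_x^3,\\
h^3h_{xxx}&=\tfrac14(h^4)_{xxx}-9h^2h_xh_{xx}-6hh_x^3,\\
h^2h_xh_{xxx}&=(h^2h_xh_{xx})_x-\tfrac23(hh_x^3)_x+\tfrac23h_x^4-h^2h_{xx}^2 .
\end{align*}
After integration by parts, every term except $h^2h_{xx}^2$ is controlled by the
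Lipschitz bound on $h$. Hence $\int h^2h_{xx}^2|\eta'|\,dx\le C_\eta$ for a.e.\
$t<t_1$. Letting $t\to0$, we conclude that
$\xi_\ini\in H^2_\loc((0,\infty))$. \qed

\section{Estimates in weighted spaces}\label{sec-weights}

In this section $\theta\in[0,\pi)$, $\om=\om_{\rho,L}$ and $D(r)=L+|r-\rho|$.
The constants do not depend on $M$, except in \eqref{embed} and in the proof of
Lemma \ref{lem-dense}. The function $W_0$ is comparable to $(L/D)^{3/2}$, and
\begin{equation}\label{W-der}
|W_0^{(j)}|\le CW_0D^{-j},\qquad|\om_0^{(j)}|\le C\om_0D^{-j}\qquad(j=1,2).
\end{equation}

\begin{lemma}\label{lem-weight}
\begin{enumerate}
\item If $\theta r(1-v)\le4\pi D(r)$, then $W(r,v)\ge cW_0(r)$.
\item There is a function $\Lambda$ on $(0,\infty)$ such that
\begin{equation}\label{green}
\int_S\nabla W\cdot\nabla q\,d\mu=-\int_0^\infty\Lambda\,q(\cdot,1)\,dr
\end{equation}
for all $q\in H^1_c$ that vanish near $r=0$, and
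\begin{equation}\label{robin}
|\Lambda(r)|\le CW_0(r)\Big(\frac1L+\frac1{\sqrt{Lr}}
+\min\Big\{\frac1{\theta L},\frac{\min\{r,\rho\}}{L^2}\Big\}\Big).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $-(1-v)\le u\le0$ we have $\mathsf P_v(u)\ge c/(1-v)$ and
$|re^{\theta u}-r|\le4\pi D(r)$. The second bound gives
$W_0(re^{\theta u})\ge cW_0(r)$, and the claim follows from \eqref{poisson}.

(2) By scaling we take $L=1$. We write $D=D(r)$ and $W_0=W_0(r)$. Since
$r/D\le1+\min\{r,\rho\}$, it suffices to prove
\begin{equation}\label{robin1}
|\Lambda(r)|\le CW_0\big(1+r^{-1/2}+\min\{1/\theta,\,r/D\}\big).
\end{equation}
For $\theta=0$ we have $\Lambda=(rW_0')'$, and \eqref{robin1} follows from
\eqref{W-der}. For $\theta>0$, Green's formula gives
$\Lambda=-W_v(r,1)/(\theta^2r)$. By \eqref{poisson},
\[
\Lambda(r)=\frac1r\int_0^\infty\big(W_0(re^u)+W_0(re^{-u})-2W_0(r)\big)
k_\theta(u)\,du,
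\]
where $k_\theta(u)=\theta^{-3}k(u/\theta)$ and
$k(u)=\frac\pi4\cosh(\pi u/2)\sinh^{-2}(\pi u/2)$. Uniformly in $\theta\le\pi$,
\[
k_\theta(u)\le C\min\Big\{\frac1{\theta u^2},\frac1{u^3}\Big\},\qquad
\int_0^\infty u^2k_\theta\,du\le C,\qquad
k_\theta(u)\le Ce^{-u/2}\ \ (u\ge1).
\]
We split the integral at $u_1=\min\{1,D/(4r)\}$ and at $1$.

For $u\le u_1$ we have $|re^{\pm u}-r|\le D/2$. By \eqref{W-der}, the second
difference is at most $Cu^2W_0(r/D+r^2/D^2)$. Since
$\int_0^{u_1}u^2k_\theta\,du\le C\min\{1,u_1/\theta\}$, this range contributes at
most
\[
CW_0\Big(\frac1D+\min\Big\{\frac r{D^2},\frac1{\theta D}\Big\}\Big).
\]

The range $u_1<u\le1$ occurs only if $u_1=D/(4r)$. Since $W_0$ is integrable,
$\int_{-1}^1W_0(re^u)\,du\le C/r$. This range therefore contributes at most
\[
\frac Cr\min\Big\{\frac1{\theta u_1},\frac1{u_1^2}\Big\}
\Big(W_0+\frac1{ru_1}\Big)\le\frac C{D^2}\min\Big\{\frac1\theta,\frac rD\Big\},
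\]
and $D^{-2}\le CW_0$.

For $u\ge1$ we substitute $r'=re^{\pm u}$. The contribution is at most
\[
C\int_0^\infty\frac{|W_0(r')-W_0(r)|}{\sqrt{rr'}\,(r+r')}\,dr' .
\]
By \eqref{W-der},
\[
|W_0(r')-W_0(r)|\le CW_0\min\{1,r+r'\}+W_0(r')\,\mathbf 1_{\{|r-r'|\ge D/2\}} .
\]
The first term gives at most $CW_0r^{-1/2}$. In the second term,
$\max\{r,r'\}\ge D/2$, so the denominator is at least
$cD^{3/2}\min\{r,r'\}^{1/2}$. This term gives at most
\[
CD^{-3/2}\int_0^\infty W_0(r')\big(r^{-1/2}+r'^{-1/2}\big)dr'
\le CW_0(1+r^{-1/2}).
\]
The three estimates together prove \eqref{robin1}.
\end{proof}

For $\om\in\WW_1$, that is $L\ge M\ell(\rho)$, we deduce
\begin{equation}\label{small}
\ell\le2M^{-3/4}D,\qquad|\Lambda|\le CM^{-1/2}(\ell^2+r^{-1/2})\,W_0 .
\end{equation}
Indeed, $\ell(r)\le\ell(\rho)+|r-\rho|^{1/4}\le D/M+D^{1/4}$ and $D\ge M$. For the
second estimate let $r_*=\min\{r,\rho\}$ and $\ell_*=\ell(r_*)$. Then
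$L\ge M\ell_*\ge M$, and by \eqref{ell} the minimum in \eqref{robin} is at most
\[
M^{-1}\ell_*^{-2}\min\{\ell_*/\theta,r_*\}\le M^{-1}\ell_*^2\le M^{-1}\ell(r)^2 .
\]

\begin{lemma}[Trace and embedding]\label{lem-trace}
Let $(g,p)\in V$. For $\om\in\WW_1$ we have
\begin{equation}\label{trace}
\int_0^\infty\om_0\,(\ell^2+r^{-1/2})\,|g_r|^2dr
\le C\big(\|g\|_\om^2+\|\nabla p\|_\om^2\big).
\end{equation}
For all $T>0$ we have
\begin{equation}\label{embed}
\|g\|_\infty\le C\big(|g|_T+T^{1/2}|\nabla p|_T\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $r_0=0$, $\ell_j=\ell(r_j)$ and $r_{j+1}=r_j+\ell_j$. Put
\[
I_j=(r_j,r_{j+1}),\qquad v_j=\frac{\ell_j^4}{1+r_j}\le1,\qquad
Q_j=I_j\times(1-v_j,1).
\]
By \eqref{ell}, $\theta rv_j\le2\pi\ell_j$ on $I_j$. We claim that there are
constants $c_j$ with
\begin{equation}\label{local0}
\int_{I_j}(\ell_j^2+r^{-1/2})\,|g_r-c_j|^2dr\le C\int_{Q_j}|\nabla p|^2d\mu .
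\end{equation}
For $j=0$ we have $Q_0=(0,1)^2$. We regard $p$ as a function on the unit
half-disc. The claim follows from Poincar\'e's inequality, the trace embedding
into $L^6$, and $r^{-1/2}\in L^{3/2}(I_0)$. For $j\ge1$ we have $r\ge1$, and we
map $Q_j$ affinely onto the unit square. The gradient in the new variables is
bounded by $C\ell_j|\nabla p|$, and the density of $\mu$ is
$r\ell_jv_j\ge\ell_j^5/2$. The trace and Poincar\'e inequalities on the square
give
\[
\ell_j^{-1}\int_{I_j}|g_r-c_j|^2dr\le C\ell_j^{-3}\int_{Q_j}|\nabla p|^2d\mu,
\]
which is \eqref{local0}.

Comparing $g$ with the affine function $g(r_j)+c_j(r-r_j)$, we get
\[
\ell_j|g(r_j)|^2+\ell_j^3|c_j|^2
\le C\int_{I_j}\big(|g|^2+\ell_j^2|g_r-c_j|^2\big)dr .
\]
Consequently
\begin{equation}\label{local}
\ell_j\sup_{I_j}|g|^2+\int_{I_j}(\ell^2+r^{-1/2})|g_r|^2dr
\le C\int_{I_j}|g|^2dr+C\int_{Q_j}|\nabla p|^2d\mu .
\end{equation}
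By \eqref{small}, $\ell_j\le2D$ on $I_j$. Hence $\om_0$ is comparable to a
constant on $I_j$, and Lemma \ref{lem-weight}(1) gives $\om\ge c\,\om_0$ on $Q_j$.
We multiply \eqref{local} by $\om_0(r_j)$ and sum over $j$ to obtain
\eqref{trace}. The weight $\om_{r_j,M\ell_j}\in\WW_1$ is at least $c/(M\ell_j)$ on
$Q_j$. So \eqref{local} also gives \eqref{embed} for $T=1$, and scaling gives it
for all $T$.
\end{proof}

Boundary values are extended by means of the cut-off function
\[
\chi_T(r,v)=\big(1-\theta r(1-v)/\ell_T(r)\big)_+ .
\]

\begin{lemma}[Extension]\label{lem-ext}
For $\om\in\WW_1$ and $e\in H^1_\loc([0,\infty))$ we have
\[
\|\nabla(\chi_1e)\|_{1/\om}^2
\le C\int_0^\infty\om_0^{-1}\big(\ell^2|e|^2+\ell^4|e'|^2\big)dr .
\]
\end{lemma}

\begin{proof}
By \eqref{ell}, $|\nabla\chi_1|\le C/\ell$ and
$\int_0^1\mathbf 1_{\{\chi_1>0\}}\,r\,dv=\min\{r,\ell/\theta\}\le\ell^4$. On the
support of $\chi_1$ we have $\om\ge c\,\om_0$, by \eqref{small} and Lemma
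\ref{lem-weight}(1).
\end{proof}

\begin{lemma}[Density]\label{lem-dense}
Every $(g,p)\in V$ is the limit in $V$, as $R\to\infty$, of pairs in $V_c$ that
agree with it for $r<R$.
\end{lemma}

\begin{proof}
We fix one weight $\om\in\WW_1$. From \eqref{poisson} we read off
\[
\cos(\pi v/2)\,\mathsf P_0\le\mathsf P_v\le\mathsf P_0/\cos(\pi v/2).
\]
Moreover $W_0(r)\le Cr^{-1/4}$ and $\mathsf P_0(u)\le e^{-\pi|u|/2}$, so that
$W(r,0)\le Cr^{-1/4}$. The function $\cos(\pi v/2)^{-3/4}$ is integrable on
$(0,1)$. Hence $\bar\om(r)=\int_0^1\om\,dv$ satisfies
\[
\bar\om\int_0^1\om^{-1}dv\le C,\qquad
\bar\om\le Cr^{-3/16}\le Cr\,\om_0\quad\text{for }r\ge1 .
\]
Integration in $v$ gives
\[
|p(r,v)|^2\le2|g_r|^2+2\pi^2r^2\int_0^1\om|\nabla p|^2dv\int_0^1\om^{-1}dv .
\]
With \eqref{trace} it follows that $\int_{\{r>1\}}\om|p|^2r^{-2}d\mu<\infty$. Let
$\zeta_R(r)$ be a standard cut-off function, equal to $1$ for $r\le R$ and to $0$
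for $r\ge2R$. Then $(\zeta_Rg,\zeta_Rp+\zeta_R'g)\in V_c$. Its squared distance
to $(g,p)$ is at most
\[
C\int_R^\infty\om_0\,(|g|^2+|g_r|^2)\,dr
+C\int_{\{r>R\}}\om\,\big(|\nabla p|^2+r^{-2}|p|^2\big)d\mu,
\]
which tends to zero.
\end{proof}

The next lemma is the central estimate of the paper.

\begin{lemma}[Weighted coercivity]\label{lem-mult}
Let $T>0$, $\om\in\WW_T$ and $(g,p)\in V$. Set
\[
\varphi=\om_0g,\qquad q=\om p+\chi_T\,\om_0'\,g,\qquad
E^2=T^{-1}\|g\|_\om^2+\|\nabla p\|_\om^2 .
\]
With a universal constant $C_0\ge1$, independent of $M$, we have
\begin{equation}\label{coercive}
\|\nabla q\|_{1/\om}\le C_0E,\qquad
\Re\int_S\nabla p\cdot\nabla\bar q\,d\mu\ge\|\nabla p\|_\om^2-C_0M^{-1/2}E^2 .
\end{equation}
Moreover, $(\varphi,q)$ is an admissible test pair: there are
$(\varphi_n,q_n)\in V_c$ with $\varphi_n(0)=\varphi(0)$ and
$\|\varphi_n-\varphi\|_{1/\om}+\|\nabla(q_n-q)\|_{1/\om}\to0$.
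\end{lemma}

\begin{proof}
By scaling we take $T=1$. The map $(g,p)\mapsto(\varphi,q)$ is linear and local,
and $q(\cdot,1)=\varphi_r$. By Lemma \ref{lem-dense}, it therefore suffices to
prove \eqref{coercive} for $(g,p)\in V_c$. For $p\in H^1_c$ put
\begin{gather*}
H=\|p\,\nabla\log W\|_\om,\qquad
J=\Re\int_S\om\,\bar p\,\nabla\log W\cdot\nabla p\,d\mu,\\
b=\int_0^\infty\om_0\frac\Lambda{W_0}|p(\cdot,1)|^2dr .
\end{gather*}
Suppose first that $p$ is bounded and vanishes near $r=0$. Testing
\eqref{green} with $L^{-1}W^{-1/4}|p|^2$ gives
\[
\tfrac14H^2=2J+b .
\]
Since $|J|\le H\|\nabla p\|_\om$, we conclude that
\begin{equation}\label{hardy}
H^2\le64\|\nabla p\|_\om^2+8|b|,\qquad J\ge-\tfrac12|b| .
\end{equation}
Every $p\in H^1_c$ is an $H^1$-limit of such functions, by truncation and a
logarithmic cut-off at $r=0$. The form $b$ is continuous under this limit, by
\eqref{small} and the trace embedding into $L^6$. The first inequality in
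\eqref{hardy}, applied to differences, shows that $H$ and $J$ converge as well.
So \eqref{hardy} holds for all $p\in H^1_c$.

For $(g,p)\in V_c$, \eqref{small} and \eqref{trace} give $|b|\le CM^{-1/2}E^2$.
Since $\nabla(\om p)=\om(\nabla p+\frac34p\nabla\log W)$, we obtain
$\|\nabla(\om p)\|_{1/\om}\le CE$ and
\[
\Re\int_S\nabla p\cdot\nabla(\om\bar p)\,d\mu=\|\nabla p\|_\om^2+\tfrac34J
\ge\|\nabla p\|_\om^2-CM^{-1/2}E^2 .
\]
Finally, Lemma \ref{lem-ext}, \eqref{W-der}, \eqref{small} and \eqref{trace} give
\[
\|\nabla(\chi_1\om_0'g)\|_{1/\om}^2
\le CM^{-3/2}\int_0^\infty\om_0\,(|g|^2+\ell^2|g_r|^2)\,dr\le CM^{-3/2}E^2 .
\]
Together, these estimates prove \eqref{coercive}.
\end{proof}

\section{Uniform estimates for the linear operator}\label{sec-linear}

\subsection{The resolvent}

We now fix $M$ by requiring
\begin{equation}\label{fix-M}
C_0M^{-1/2}=y_0/4,\qquad\text{where }y_0=(4C_0)^{-2},
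\end{equation}
and we let $\Sigma=\{\lambda\ne0:|\arg\lambda|<\pi/2+y_0/4\}$.

\begin{lemma}\label{lem-res}
Let $\lambda\in\Sigma$, and let $G$ and $F$ have finite weighted norms. There is
exactly one $(g,p)=\mathsf R(\lambda)(G,F)\in V_0$ with
\begin{equation}\label{resolvent}
\lambda\int_0^\infty(g-G)\,\bar\varphi\,dr
+\int_S(\nabla p+F)\cdot\nabla\bar q\,d\mu=0
\end{equation}
for all $(\varphi,q)\in V_c\cap V_0$. The operator $\mathsf R(\lambda)$ is
holomorphic in $\lambda$. For $\om\in\WW_T$ and $|\lambda|\ge1/T$,
\begin{equation}\label{est-res}
|\lambda|\,\|g\|_\om^2+\|\nabla p\|_\om^2
\le C\big(|\lambda|\,\|G\|_\om^2+\|F\|_\om^2\big).
\end{equation}
\end{lemma}

\begin{proof}
We first prove \eqref{est-res} for any solution in $V_0$. Since
$\WW_T\subset\WW_{1/|\lambda|}$, we may assume by scaling that $|\lambda|=T=1$. We
normalize $E=1$ and test with the pair of Lemma \ref{lem-mult}. With
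$y=\|\nabla p\|_\om^2$ and $I=\int\nabla p\cdot\nabla\bar q\,d\mu$, this gives
\[
|\lambda(1-y)+I|\le\|G\|_\om+C_0\|F\|_\om .
\]
If $y\le y_0$, then $|I|\le C_0y^{1/2}\le\frac14$, and the left-hand side is at
least $\frac12$. If $y\ge y_0$, then \eqref{coercive} and \eqref{fix-M} give
\[
\Re\big(\lambda(1-y)+I\big)\ge-y_0/4+y_0-y_0/4=y_0/2 .
\]
This proves \eqref{est-res}, and hence uniqueness.

Suppose that $G$ and $F$ are square integrable without weight. Consider the
pairs in $V_0$ for which $\int|g|^2dr+\int|\nabla p|^2d\mu$ is finite. They form
a Hilbert space, and the Lax--Milgram lemma gives a solution in this space that
depends holomorphically on $\lambda$. Such data are dense in the weighted space.
Since any two weights are comparable, \eqref{est-res} bounds the solution
operator in a fixed weighted norm, locally uniformly in $\lambda\in\Sigma$.
Existence and holomorphy for general data follow by approximation.
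\end{proof}

\subsection{Proof of Proposition \ref{prp-linear}}

\emph{Uniqueness.} Let $G=F=0$, and let $(g_1,p_1)=\int_0^t(g,p)$. Then
$\int\partial_tg_1\,\varphi\,dr+\int\nabla p_1\cdot\nabla q\,d\mu=0$ for all
$(\varphi,q)\in V_c\cap V_0$. For $\om\in\WW_1$, Lemma \ref{lem-mult} gives
$\frac d{dt}\|g_1\|_\om^2+\|\nabla p_1\|_\om^2\le C\|g_1\|_\om^2$. Hence
$(g_1,p_1)=0$.

\emph{The kernel.} Let
\[
K(t)=\frac1{2\pi i}\int e^{\lambda t}\,\mathsf R(\lambda)\,\frac{d\lambda}\lambda,
\]
where the contour is the boundary of
$\{|\arg\lambda|<\pi/2+y_0/8,\ |\lambda|>1/t\}$, oriented upwards. By Cauchy's
theorem, the radius $1/t$ may be replaced by any positive number. Thus $K$ grows
at most exponentially, and its Laplace transform is $\mathsf R(\lambda)/\lambda$.
Comparing Laplace transforms, we see that $K(t)(G,F)$ solves \eqref{linear} if
$G$ and $F$ do not depend on time.

We consider the four components of $K$ separately. To each we attach an order
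$\nu$ and the exponents $(\beta,\sigma)$ of its datum:
\[
\begin{array}{c|cccc}
 &G\mapsto g&G\mapsto\nabla p&F\mapsto g&F\mapsto\nabla p\\ \hline
\nu&0&1/2&-1/2&0\\
(\beta,\sigma)&(3/4,0)&(3/4,0)&(1/4,1/2)&(1/4,1/2)
\end{array}
\]
In each case $0<\beta-\nu<1$ and $\sigma+\nu<1$. The pair
$(\beta-\nu,\sigma+\nu)$ equals $(\frac34,0)$ for the output $g$ and
$(\frac14,\frac12)$ for the output $\nabla p$. From now on $K$ denotes one
component and $u$ its datum. By \eqref{est-res}, in the operator norm for
$\om\in\WW_{T'}$,
\begin{equation}\label{kernel}
\|K^{(j)}(t)\|\le Ct^{-\nu-j}\qquad\text{for }0<t\le T',\ \ j=0,1,2 .
\end{equation}

\emph{Existence.} We define
\begin{equation}\label{duhamel}
w(t)=K(t)u(t)+\int_0^tK'(t-\tau)\big(u(\tau)-u(t)\big)d\tau .
\end{equation}
The integral converges absolutely because $\beta>\nu$ and $\sigma<1$. If $K$ is
replaced by $K(\cdot+d)$ with $d>0$, the right-hand side is the derivative of the
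convolution of this kernel with $u$. Letting $d\to0$, we get $w=(K*u)'$ for
$t>0$. Since $\sigma+\nu<1$, we also have $K*u\to0$ as $t\to0$.

The four components together define a function $(g,p)$ with values in $V_0$,
because the full kernel takes values in this space and the integrals converge
in it. By the case of constant data, the convolution of the full kernel with
$(G,F)$ solves \eqref{linear} with data $\int_0^t(G,F)$. Differentiation in $t$
shows that $(g,p)$ solves \eqref{linear}.

\emph{The estimate.} We claim that
\begin{equation}\label{multiplier}
[w]_{\beta-\nu,\sigma+\nu}\le C[u]_{\beta,\sigma}.
\end{equation}
By scaling, it suffices to consider $t=1$, $\frac12\le t'<1$, $\om\in\WW_1$ and
$[u]_{\beta,\sigma}=1$. Since $\WW_1\subset\WW_\tau$ for $\tau\le1$, we have
\[
\|u(\tau)\|_\om\le\tau^{-\sigma},\qquad
\|u(t_1)-u(\tau)\|_\om\le C(t_1-\tau)^\beta\tau^{-\sigma}
\]
for $0<\tau\le t_1$ and $\frac12\le t_1\le1$. With \eqref{kernel} this gives
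$\|w(1)\|_\om\le C$. Let $d=1-t'$. From \eqref{duhamel} we obtain
\begin{align*}
w(1)-w(t')={}&\int_0^{t'}\big(K'(1-\tau)-K'(t'-\tau)\big)
\big(u(\tau)-u(t')\big)d\tau\\
&+\int_{t'}^1K'(1-\tau)\big(u(\tau)-u(1)\big)d\tau\\
&+K(d)\big(u(1)-u(t')\big)+\big(K(1)-K(t')\big)u(t').
\end{align*}
The last three terms are bounded by $Cd^{\beta-\nu}$. The first is bounded by
\[
C\int_0^{t'}\min\Big\{1,\frac d{t'-\tau}\Big\}\,(t'-\tau)^{\beta-\nu-1}
\tau^{-\sigma}d\tau\le Cd^{\beta-\nu}.
\]
This proves \eqref{multiplier}. Hence
$[g]_{3/4,0}+[\nabla p]_{1/4,1/2}\le C\|(G,F)\|$. The remaining part of
$\|g\|_{\mathcal A}$ is controlled by \eqref{embed} with $T=t$, applied to
$(g,p)(t)$ and to $(g,p)(t)-(g,p)(t')$. \qed

\section{Regularity in the corner}\label{sec-corner}

Lemma \ref{lem-corner} is of classical type, cf.\ \cite{Gr}. We include the short
proof, with constants that may depend on all the data. We use the boundary
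Schauder estimate \cite[Chapters 6 and 8]{GT} in the following form. Let
$\gamma>1$ be a non-integer. A harmonic function of class $H^1$ with $C^\gamma$
values on a $C^\gamma$ part of the boundary is of class $C^\gamma$ up to that
part. Its local $C^\gamma$ norm is bounded by its $L^2$ norm on a larger set and
the $C^\gamma$ norm of its boundary values.

\begin{proof}[Proof of Lemma \ref{lem-corner}]
Only a neighbourhood of the contact point needs to be considered, and we place
this point at the origin. For an integer $1\le j<\gamma$, the harmonic polynomial
$\Im z^j$ vanishes on the substrate. On the interface it equals
$r^j\sin(j\theta)+o(r^j)$, and $\sin(j\theta)\ne0$ because $j\theta<\pi$.
Subtracting multiples of these polynomials one after the other, we may assume
that all derivatives of $b$ of order less than $\gamma$ vanish at $0$. In
particular $|b(r)|\le Cr^\gamma$ near $0$.

Choose $\theta'\in(\theta,\pi/\gamma)$ and $d>0$ such that $0<\arg z<\theta'$ in
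$\Omega\cap\{|z|<2d\}$. In this set $\Im z^\gamma\ge c|z|^{\gamma-1}\Im z$. On the
arc $|z|=d$ we have $|\psi|\le C\Im z$, since $\psi$ is Lipschitz there and
vanishes on the substrate. Hence $|\psi|\le C\Im z^\gamma$ on the boundary of
$\Omega\cap\{|z|<d\}$. The maximum principle for $H^1$ solutions gives
$|\psi|\le C|z|^\gamma$ in this domain.

For $0<k<d/4$, the functions $k^{-\gamma}\psi(kz)$ are therefore uniformly
bounded on $k^{-1}\Omega\cap\{\frac14<|z|<4\}$. The rescaled interfaces and the
rescaled boundary values are uniformly bounded in $C^\gamma$. The Schauder
estimate gives a uniform $C^\gamma$ bound on
$k^{-1}\Omega\cap\{\frac12<|z|<2\}$. Thus $|\nabla^j\psi|\le C|z|^{\gamma-j}$ for
all integers $j<\gamma$, and the H\"older seminorm of the highest derivatives is
bounded uniformly on dyadic annuli. These two facts imply that $\psi$ is of class
$C^\gamma$ up to the corner.
\end{proof}

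\end{document}
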